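\documentclass[12pt,centertags,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\dsh}{\mathrm{DSH}}

\title{The optimal exponential rate of mixing for H\'enon-Sibony maps of $\C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

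\begin{document}

\begin{abstract}
Let $f$ be a H\'enon-Sibony map of $\C^k$ and let $d$ be the smaller of the algebraic degrees of $f$ and $f^{-1}$. We prove that the correlations of plurisubharmonic observables with respect to the equilibrium measure are $O(n^4d^{-n})$, and that the same exponential rate governs mixing of all orders. For H\'enon maps the best previous bound was $d^{-n/2}$. The base $d$ cannot be improved for any $f$, and a polynomial factor is in general necessary.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider a polynomial automorphism $f$ of $\C^k$, viewed as a birational map of $\P^k$, and write $I_+$ and $I_-$ for the indeterminacy sets of $f$ and $f^{-1}$. When these sets are non-empty and disjoint, $f$ is called a \textit{H\'enon-Sibony map}. The generalized H\'enon maps of $\C^2$ are the basic examples.

We will use the following facts, for which see \cite{sibony,rigidity}. The set $I_\mp$ is attracting for $f^{\pm1}$, and $f^{\pm1}$ sends the points at infinity outside $I_\pm$ into $I_\mp$. Let $d_\pm\geq2$ be the algebraic degree of $f^{\pm1}$. There is an integer $1\leq s\leq k-1$ with $\dim I_-=s-1$ and $d_+^s=d_-^{k-s}$. If $\omega$ is the Fubini-Study form of mass $1$, the numbers $\delta_p:=\int_{\C^k}f^*\omega^p\wedge\omega^{k-p}$ are equal to $d_+^p$ for $p\leq s$ and to $d_-^{k-p}$ for $p\geq s$. In particular,
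\begin{equation}\label{degrees}
\delta_{s-1}=\delta_s/d_+\quad\text{and}\quad\delta_{s+1}=\delta_s/d_-.
\end{equation}

The \textit{Green functions} $G^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|$ are H\"older continuous and plurisubharmonic (p.s.h.). The function $G:=\max\{G^+,G^-\}$ differs from $\log^+\|z\|$ by a bounded function, and $K:=\{G=0\}$ is the compact set of points with bounded full orbit. The \textit{equilibrium measure}
$$\mu:=(\ddc G^+)^s\wedge(\ddc G^-)^{k-s}$$
is an invariant probability measure on $K$ which gives no mass to pluripolar sets. We set
$$C_n(\varphi,\psi):=\int(\varphi\circ f^n)\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu,$$
$$d:=\min\{d_+,d_-\},\qquad a:=4\ \text{ if }k=2s,\qquad a:=2\ \text{ if }k\neq2s.$$

For $k=2s$ and $\Cc^2$ observables, Dinh \cite{dinh} proved that $C_n=O(d^{-n/2})$. Vigny \cite{vigny} obtained the bound $O(d_+^{-sn/k})$ for all $k$ and $s$; note that $d_+^{s/k}=d_-^{(k-s)/k}<d$. For $k=2s$, Wu \cite{wu} extended Dinh's estimate to bounded p.s.h.\ observables, and got $O(n^2d^{-n/2})$ for d.s.h.\ ones. Exponential mixing of all orders is due to Bianchi-Dinh \cite{bd} for H\"older observables (see also \cite{dtv}) and to Vergamini-Wu \cite{vw} for d.s.h.\ observables. In these later works the rate is at best $d^{-n/2}$ when $k=2s$. For automorphisms of compact K\"ahler manifolds, Vergamini \cite[Remark 4.6]{vergamini} asks whether the analogous rate is optimal or could be replaced by its square.

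Our first result gives this square for H\'enon-Sibony maps, up to a polynomial factor. No relation between $k$ and $s$ is assumed.

\begin{theorem}\label{main}
Let $f$ be a H\'enon-Sibony map of $\C^k$ and let $D$ be an open neighborhood of $K$. There is a constant $c>0$ such that
$$|C_n(\varphi,\psi)|\leq c\,(n+1)^ad^{-n}\|\varphi\|_{L^\infty(D)}\|\psi\|_{L^\infty(D)}$$
for all $n\geq0$ and all bounded p.s.h.\ functions $\varphi,\psi$ on $D$.
\end{theorem}

By linearity, the same rate holds for $\Cc^2$ observables.

\medskip

Let us describe the method. The proofs in \cite{dinh,vigny,wu} cut the time interval at one instant $j$ and lead to an error $d_+^{-j}+d_-^{-(n-j)}$. We replace this sum by a product. We compose $f$ at each step with a random automorphism of $\P^k$, exponentially close to the identity. The correlation then becomes the integral of a smooth form on a projective variety of perturbed orbits. On this variety we integrate by parts at every instant, first with $\dbar$ and then with $\partial$. In the resulting terms $f$ acts, except during a bounded number of steps, on forms of bidegree $(s\pm1,s\pm1)$ or $(s\pm1,s\mp1)$. So by \eqref{degrees} each step gains a factor $1/d$.

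Several ingredients come from earlier work. Regularization by automorphisms is taken from \cite{superpot}. Potentials of the diagonal are combined with the Cauchy-Schwarz inequality in \cite{vigny}. The control of the action in bidegree $(p,q)$ by $\sqrt{\delta_p\delta_q}$ goes back to \cite{dinh-laminar}. For Anosov diffeomorphisms, the rate of mixing is related to the action on forms of neighboring degrees in \cite{bkl,galli}. The truncation and extension of observables follow \cite{wu}.

\medskip

A function $u$ on $\P^k$ is \textit{d.s.h.}\ if it agrees off a pluripolar set with a difference of two quasi-p.s.h.\ functions. Its norm is $\|u\|_\dsh:=|\int u\,\omega^k|+\min\|T^\pm\|$, where $T^\pm$ run over the positive closed currents with $\ddc u=T^+-T^-$. Let $\Q$ be the set of $\omega$-p.s.h.\ functions $u$ with $-1\leq\max u\leq0$. Every $u$ with $\|u\|_\dsh\leq1$ is a fixed multiple of a difference of two elements of $\Q$. By \cite{dns}, $\mu$ is \textit{moderate}: there are $c,\alpha>0$ such that
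\begin{equation}\label{mod}
\mu\{u<-M\}\leq ce^{-\alpha M}\quad\text{for all }u\in\Q\text{ and }M\geq0.
\end{equation}
The second result allows unbounded observables, in any number.

\begin{theorem}\label{allorders}
Let $f$ be a H\'enon-Sibony map of $\C^k$ and let $\kappa\geq1$. There is a constant $c_\kappa>0$ such that for all d.s.h.\ functions $\varphi_0,\dots,\varphi_\kappa$ on $\P^k$ and all integers $n_0\leq\dots\leq n_\kappa$,
$$\Big|\int\prod_{i=0}^\kappa\varphi_i\circ f^{n_i}\,d\mu-\prod_{i=0}^\kappa\int\varphi_i\,d\mu\Big|\leq c_\kappa(n+1)^{a+\kappa-1}d^{-n}\prod_{i=0}^\kappa\|\varphi_i\|_\dsh,$$
where $n:=\min_i(n_{i+1}-n_i)$.
\end{theorem}

To discuss sharpness, let $c_n(D)$ be the supremum of $|C_n(\varphi,\psi)|$ over all p.s.h.\ functions $\varphi,\psi:D\to[-1,1]$.

\begin{theorem}\label{sharp}
{\rm(1)} For every H\'enon-Sibony map and every bounded open neighborhood $D$ of $K$, there is $c>0$ with $c_n(D)\geq cd^{-n}$ for all $n$. Hence $c_n(D)^{1/n}\to1/d$.

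{\rm(2)} For the H\'enon map $f(z,w)=(100(z^2-1)-w,z)$ and $D=\{|z|<3,\,|w|<3\}$, there is $c>0$ with $c_n(D)\geq cn^22^{-n}$ for all large $n$.
\end{theorem}

\begin{remark}\rm
The proof of Theorem \ref{main} shows that these lower bounds also hold on the unit ball of $\dsh(\P^k)$. So the exponential rate is determined for every map. We do not determine the best power of $n$ valid for all maps. It lies between $2$ and $4$ for H\'enon maps of $\C^2$, and between $0$ and $2$ when $k\neq2s$. We make no claim of optimality in the smaller class of $\Cc^2$ observables.
\end{remark}

\section{Estimates on perturbed orbits}

The aim of this section is Proposition \ref{key}, a mixing estimate for a random perturbation of $f$. The constants implied by $\lesssim$ depend only on $f$. We normalize $\ddc=\frac i\pi\partial\dbar$.

We will often use the following observation. Let $u$ be a smooth real function with $|u|\leq M$ and $\ddc u\geq-\chi$, where $\chi$ is a smooth positive closed $(1,1)$-form. Then
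\begin{equation}\label{basic}
\ddc u=(\ddc u+\chi)-\chi\quad\text{and}\quad\tfrac i\pi\partial u\wedge\dbar u\leq\tfrac12\ddc(u+M)^2+2M\chi.
\end{equation}
The forms $\ddc u+\chi$ and $\frac12\ddc(u+M)^2+2M\chi$ are positive and closed. They are cohomologous to $\chi$ and $2M\chi$ respectively.

\medskip

Let $\G\simeq\P^m$, with $m=k^2+2k$, be the projective space of $(k+1)\times(k+1)$ matrices, and let $\Omega$ be its Fubini-Study form. Choose affine coordinates $\zeta$ centered at the identity in which $\Omega=\frac12\ddc\log(1+\|\zeta\|^2)$. Fix a smooth convex function $\vartheta$ on $\R$ with $\vartheta(t)=t$ for $t\geq0$ and $\vartheta(t)=-1$ for $t\leq-2$. For $N\geq2$, put
$$v:=\vartheta(\log\|\zeta\|+N)-N-\tfrac12\log(1+\|\zeta\|^2).$$
This function is smooth on $\G$, and we have $|v|\leq2N$ and $\widetilde\Omega:=\Omega+\ddc v\geq0$. Define
$$\rho:=\Omega^m,\qquad\lambda:=\widetilde\Omega^m,\qquad\Xi:=\sum_{i=0}^{m-1}\Omega^i\wedge\widetilde\Omega^{m-1-i},\qquad\eta:=-\tfrac i\pi\,\partial v\wedge\Xi.$$
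Both $\rho$ and $\lambda$ are probability measures. Since $(\ddc\log\|\zeta\|)^m$ vanishes off the origin, $\lambda$ is the image under $\zeta\mapsto e^{-N}\zeta$ of a fixed smooth measure on $\{\|\zeta\|\leq1\}$. Moreover,
\begin{equation}\label{eta}
\lambda-\rho=\ddc v\wedge\Xi=\dbar\eta=\partial\overline\eta\quad\text{and}\quad\partial\eta=0.
\end{equation}

Let $Z\subset\P^k\times\P^k\times\G$ be the set of $(y,x,g)$ such that $g$ maps the line $y\subset\C^{k+1}$ into the line $x$. These are $k$ independent linear conditions on $g$, so the projection $\Pi:Z\to\P^k\times\P^k$ is a $\P^{m-k}$-bundle. Integration along its fibers gives
\begin{equation}\label{fiber}
\Pi_*(\Omega^m)=\sum_{p=0}^k\omega(y)^p\wedge\omega(x)^{k-p},\qquad\Pi_*(\Omega^{m-1})=\sum_{p=0}^{k-1}b_p\,\omega(y)^p\wedge\omega(x)^{k-1-p}
\end{equation}
for some constants $b_p\geq0$. Indeed, both forms are positive and invariant under $U(k+1)\times U(k+1)$, so they are polynomials in $\omega(y)$ and $\omega(x)$. The first one is an average of graphs of automorphisms, so it is cohomologous to the diagonal.

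\medskip

Fix integers $3\leq n\leq q$. Consider the variables
\begin{equation}\label{list}
x_{-q},\ y_{-q+1},\ g_{-q+1},\ x_{-q+1},\ \dots,\ x_{q-1},\ y_q,\ g_q,\ x_q,
\end{equation}
with $x_j,y_j\in\P^k$ and $g_j\in\G$. Let $\M$ be the closure of the set on which, for all $-q<j\leq q$, the matrix $g_j$ is invertible, $x_{j-1}\in\C^k$, and
$$y_j=f(x_{j-1}),\qquad x_j=g_j(y_j).$$
It is an irreducible projective variety of dimension $k+2qm$, birationally parametrized by $x_0$ and the $g_j$. All forms below are smooth on the ambient product of projective spaces, so Stokes' formula applies on $\M$ and on its projections \cite[Chapter III]{demailly}.

We call $j$ a \textit{slot}. We write $\omega_j:=\omega(x_j)$, and $v_j,\Omega_j,\rho_j,\lambda_j,\Xi_j,\eta_j$ for the above objects in the variable $g_j$. Let $\gamma$ be a wedge product in which the slots of a set $S$, and no others, carry a factor depending on $g_j$. Define
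$$\lp\gamma\rp:=\delta_s^{-2q}\int_\M\gamma\wedge\omega_{-q}^{k-s}\wedge\omega_q^s\wedge\bigwedge_{j\notin S}\lambda_j.$$
In other words, every unoccupied slot is filled with $\lambda_j$. Wedge signs are omitted inside the brackets.

A smooth real function $\Psi$ of $(x_t)_{t\leq0}$ is called \textit{admissible} if $|\Psi|\leq N$ and $\ddc\Psi\geq-\chi_\Psi$, where $\chi_\Psi$ is a smooth positive closed form cohomologous to a convex combination of the $\omega_t$ with $t\leq0$. Admissible functions of $(x_t)_{t\geq n}$ are defined in the same way, using the $\omega_t$ with $t\geq n$. Put
$$e_j:=d_+^{-j}d_-^{-(n-j)}.$$

\begin{proposition}\label{key}
If $\Psi$ and $\Phi$ are admissible functions of $(x_t)_{t\leq0}$ and $(x_t)_{t\geq n}$ respectively, then
$$\big|\lp\Psi\Phi\rp-\lp\Psi\rp\lp\Phi\rp\big|\lesssim N^2\Big(\sum_{j=1}^n\sqrt{e_j}\Big)^2\lesssim N^2n^{a-2}d^{-n}.$$
\end{proposition}

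The second inequality is clear, because $d_+=d_-$ exactly when $k=2s$. The first one needs three lemmas. We begin by showing that a slot carrying $\rho$ separates the past from the future.

\begin{lemma}\label{cut}
Let $\M'$ and $\M''$ be the projections of $\M$ to the variables which precede and follow $g_j$ in \eqref{list}. If $\gamma'$ and $\gamma''$ are forms in these two groups of variables, then
$$\int_\M\gamma'\wedge\rho_j\wedge\gamma''=\sum_{p=0}^k\int_{\M'}\gamma'\wedge\omega(y_j)^p\int_{\M''}\omega_j^{k-p}\wedge\gamma''.$$
\end{lemma}

\begin{proof}
Up to proper analytic subsets, $\M\to\M'\times\M''$ is the pull-back of the bundle $Z$ by $(y_j,x_j)$. Apply Fubini's theorem and \eqref{fiber}.
\end{proof}

\begin{lemma}\label{numbers}
We have $\lp1\rp=1$. For $t'\leq0$, $t\geq n$ and $l,l'\in[1,n]$ with $l<l'$ in the last estimate,
$$\lp\omega_t\,\Xi_l\rp\lesssim d_-^{-(n-l)},\qquad\lp\omega_{t'}\,\Xi_l\rp\lesssim d_+^{-l},\qquad\lp\omega_{t'}\,\omega_t\,\Xi_l\,\Xi_{l'}\rp\lesssim d_+^{-l}d_-^{-(n-l')}.$$
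The values are unchanged if some of the $\lambda_j$ are replaced by $\rho_j$.
\end{lemma}

\begin{proof}
These integrals depend only on cohomology classes. So we can replace each $\lambda_j$ by $\Omega_j^m$ and each $\Xi_l$ by $m\Omega_l^{m-1}$. Integrate over all the $g_j$ using \eqref{fiber}. We get a sum of integrals of monomials over $\Gamma^{2q}\times\P^k$, where the $j$-th copy of the closed graph $\Gamma$ of $f$ has coordinates $(x_{j-1},y_j)$ and the last factor has coordinate $x_q$.

A monomial contributes only if it has degree $k$ on each factor. Reading from right to left, this forces the exponent of $\omega(y_j)$ to be
$$p_j=s+\#\{\text{factors }\omega_i\text{ in the bracket with }i\geq j\}-\#\{\text{factors }\Xi_i\text{ with }i\geq j\}.$$
The $j$-th copy of $\Gamma$ then contributes $\delta_{p_j}$. So the bracket is $\prod_j(\delta_{p_j}/\delta_s)$ times a product of at most two constants $mb_p$, one for each factor $\Xi$.

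For $\lp1\rp$, all $p_j$ are equal to $s$. In the other three cases, $p_j\neq s$ only as follows. In the first, $p_j=s+1$ for $l<j\leq t$. In the second, $p_j=s-1$ for $t'<j\leq l$. In the third, $p_j=s-1$ for $t'<j\leq l$ and $p_j=s+1$ for $l'<j\leq t$. We conclude by \eqref{degrees}.
\end{proof}

The next lemma is the integration by parts. It will be used in two situations:
\begin{itemize}
\item[(i)] $\nabla=\dbar$, $\xi_j=\eta_j$ and $W=1$;
\item[(ii)] $\nabla=\partial$, $\xi_j=\overline\eta_j$ and $W$ is a product of one or two forms $\eta_i$ with $1\leq i\leq n$.
\end{itemize}
In both, \eqref{eta} gives $\nabla\xi_j=\lambda_j-\rho_j$, and each factor of $W$ is $\nabla$-closed. Let $j_1<\dots<j_r$ be the slots of $[1,n]$ not occupied by $W$.

\begin{lemma}\label{parts}
Let $A$ and $B$ be forms of pure degree in $(x_t)_{t\leq0}$ and $(x_t)_{t\geq n}$ respectively. Then $\lp A\,B\,W\rp$ is the sum, with suitable signs, of the terms
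\begin{equation}\label{good}
\lp A\,\nabla B\,\xi_{j_1}W\rp,\qquad\lp\nabla A\,B\,\xi_{j_r}W\rp,\qquad\lp\nabla A\,\nabla B\,\xi_{j_i}\xi_{j_{i+1}}W\rp\quad(1\leq i<r)
\end{equation}
and of the terms
\begin{equation}\label{split}
\lp A\,B\,\rho_{j_1}W\rp,\qquad\lp\nabla A\,B\,\xi_{j_i}\rho_{j_{i+1}}W\rp\quad(1\leq i<r).
\end{equation}
\end{lemma}

\begin{proof}
Put $E_j:=\lp\nabla A\,B\,\xi_jW\rp$. Writing $\lambda_{j_1}=\rho_{j_1}+\nabla\xi_{j_1}$ and using Stokes' formula, we get
$$\lp A\,B\,W\rp=\lp A\,B\,\rho_{j_1}W\rp\pm\lp A\,\nabla B\,\xi_{j_1}W\rp\pm E_{j_1}.$$
Let $j=j_i$ and $l=j_{i+1}$. Since $\nabla(\xi_j\wedge\xi_l)=(\lambda_j-\rho_j)\wedge\xi_l-\xi_j\wedge(\lambda_l-\rho_l)$ and $\nabla^2=0$, Stokes' formula also gives
$$E_l-E_j=\pm\lp\nabla A\,\nabla B\,\xi_j\xi_lW\rp+\lp\nabla A\,B\,\rho_j\xi_lW\rp-\lp\nabla A\,B\,\xi_j\rho_lW\rp.$$
The middle term vanishes. Indeed, when we apply Lemma \ref{cut} at the slot $j$, each integral over $\M'$ is that of $\nabla A$ times a $\nabla$-closed form. Summing over $i$ expresses $E_{j_1}$ in terms of $E_{j_r}$ and proves the lemma.
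\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{numbers}, the bracket defines a probability measure. After subtracting constants we can assume that $\lp\Psi\rp=\lp\Phi\rp=0$ and $|\Psi|,|\Phi|\leq2N$.

\smallskip\noindent\textit{Step 1.} Apply Lemma \ref{parts} in situation (i) to $A=\Psi$ and $B=\Phi$. We first bound the terms \eqref{split}.

Let $1\leq l\leq n$ and let $\gamma$ involve only variables preceding $g_l$. When Lemma \ref{cut} is applied to $\lp\gamma\,\rho_l\,\Phi\rp$, only $p=s$ contributes, by the degree on $\M''$. So this bracket is the product of a linear form in $\gamma$ and a linear form in $\Phi$. As $\lp\rho_l\rp=1$, it follows that
$$\lp\gamma\,\rho_l\,\Phi\rp=\lp\gamma\,\rho_l\rp\lp\rho_l\,\Phi\rp.$$
By \eqref{eta}, Stokes' formula, \eqref{basic} and Lemma \ref{numbers},
$$|\lp\rho_l\,\Phi\rp|=|\lp(\lambda_l-\rho_l)\Phi\rp|=|\lp v_l\,\ddc\Phi\,\Xi_l\rp|\lesssim Nd_-^{-(n-l)}.$$
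In the same way,
$$|\lp\dbar\Psi\,\eta_j\,\rho_{j+1}\rp|=|\lp v_j\,\ddc\Psi\,\Xi_j\,\rho_{j+1}\rp|\lesssim Nd_+^{-j}.$$
Finally $|\lp\Psi\rho_1\rp|\leq2N$. Hence the terms \eqref{split} contribute $O(N^2\sum_je_j)$, which is within the desired bound.

\smallskip\noindent\textit{Step 2.} The remaining terms are
$$\lp\Psi\,\dbar\Phi\,\eta_1\rp,\qquad\lp\dbar\Psi\,\Phi\,\eta_n\rp,\qquad\lp\dbar\Psi\,\dbar\Phi\,\eta_j\eta_{j+1}\rp\quad(1\leq j<n).$$
Write each of them as $\lp A\,B\,W\rp$ and apply Lemma \ref{parts} in situation (ii).

This time all the terms \eqref{split} vanish. To see this, apply Lemma \ref{cut} at the slot carrying $\rho$. Apart from factors of type $(p,p)$, the form to be integrated over $\M''$ is $\dbar\Phi$ in the first case, $\eta_n$ in the second, and $\dbar\Phi$ or $\dbar\Phi\wedge\eta_j\wedge\eta_{j+1}$ in the third. Its holomorphic and antiholomorphic degrees differ by one, so its integral is zero.

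Each surviving term is described by two pairs $(O,S)$ and $(O',S')$. Here $O,O'\subset\{\Psi,\Phi\}$ are the sets of functions to which $\dbar$ and $\partial$ have been applied, and $S,S'$ are the disjoint sets of slots carrying $\eta$ and $\overline\eta$. Each of the two pairs has one of the forms
$$(\{\Phi\},\{l\})\text{ with }l\leq3,\qquad(\{\Psi\},\{l\})\text{ with }l\geq n-2,$$
$$(\{\Psi,\Phi\},\{l,l'\})\text{ with }l<l'\leq l+3.$$
In all three cases, Lemma \ref{numbers} gives
\begin{equation}\label{mass}
\mathcal E(O,S):=\Big\lp\bigwedge_{u\in O}\chi_u\bigwedge_{j\in S}\Xi_j\Big\rp\lesssim e_{\min S},
\end{equation}
and likewise for $(O',S')$. Each value of $(\min S,\min S')$ occurs for at most four terms. So it is enough to show that each term is $O\big(N^2\sqrt{\mathcal E(O,S)\,\mathcal E(O',S')}\big)$.

\smallskip\noindent\textit{Step 3.} For $u\in O\cap O'$, we split $\ddc u$ as in \eqref{basic}. Up to constant factors, our term becomes a sum of at most four brackets $\lp h\,\theta\,\overline{\theta'}\,R\rp$, where
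$$\theta:=\bigwedge_{j\in S}\partial v_j\wedge\bigwedge_{u\in O'\setminus O}\partial u,\qquad\theta':=\bigwedge_{l\in S'}\partial v_l\wedge\bigwedge_{u\in O\setminus O'}\partial u,$$
$$h:=\prod_{u\notin O\cup O'}u,\qquad R:=\bigwedge_{j\in S\cup S'}\Xi_j\wedge\bigwedge_{u\in O\cap O'}\chi'_u,$$
and $\chi_u'$ is either $\chi_u$ or $\ddc u+\chi_u$. Since $|S|=|O|$ and $|S'|=|O'|$, both $\theta$ and $\theta'$ have bidegree $(b,0)$ with $b:=|O\cup O'|$. Also $|h|\lesssim N^{2-b}$.

The form $R$ and the forms hidden in the bracket are sums of products of positive $(1,1)$-forms. So the Cauchy-Schwarz inequality gives
$$|\lp h\,\theta\,\overline{\theta'}\,R\rp|\lesssim N^{2-b}\,\lp i^{b^2}\theta\,\overline\theta\,R\rp^{1/2}\,\lp i^{b^2}\theta'\,\overline{\theta'}\,R\rp^{1/2}.$$
The form $i^{b^2}\theta\wedge\overline\theta$ is the product of the $i\partial v_j\wedge\dbar v_j$ for $j\in S$ and the $i\partial u\wedge\dbar u$ for $u\in O'\setminus O$. By \eqref{basic}, these $b$ factors are bounded by positive closed forms cohomologous to $O(N)\Omega_j$ and $O(N)\chi_u$. After this replacement the integral can be computed in cohomology. Each slot $j\in S$ now carries the class of $\Omega_j\wedge\Xi_j$, which is that of $m\lambda_j$. Each slot $l\in S'$ still carries $\Xi_l$, and there is one factor $\chi_u$ for each $u\in O'$. Therefore
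$$\lp i^{b^2}\theta\,\overline\theta\,R\rp\lesssim N^b\mathcal E(O',S').$$
Symmetrically, $\lp i^{b^2}\theta'\,\overline{\theta'}\,R\rp\lesssim N^b\mathcal E(O,S)$. This is the required bound.
\end{proof}

\section{Proofs of the main theorems}

We now remove the perturbation. From here on, implied constants may also depend on $\kappa$, and $C>1$ denotes a constant of the same kind. Fix a ball $\B\subset\C^k$ containing $K$, and a smooth function $0\leq\tau\leq1$ with compact support in $\B$ and equal to $1$ near $K$.

There are open sets $V_\pm\subset\P^k$ with
$$\overline\B\subset V_\pm,\qquad\overline V_\pm\cap I_\pm=\varnothing,\qquad f^{\pm1}(\overline V_\pm)\subset V_\pm.$$
Indeed, $I_\pm$ has arbitrarily small neighborhoods $U$ with $f^{\mp1}(\overline U)\subset U$, and we take $V_\pm:=\P^k\setminus\overline U$. Put $G_q^\pm:=\frac12d_\pm^{-q}\log(1+\|f^{\pm q}\|^2)$ and
$$\mu_q:=(\ddc G_q^+)^s\wedge(\ddc G_q^-)^{k-s}=\delta_s^{-2q}(f^q)^*\omega^s\wedge(f^{-q})^*\omega^{k-s}.$$
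Since $G_1^\pm-G_0^\pm$ is bounded on $V_\pm\cap\C^k$, we have $|G_q^\pm-G^\pm|\lesssim d^{-q}$ on $\B$. Since $f^{\pm1}$ is holomorphic near $\overline V_\pm$, the maps $f^{\pm q}:\B\to\P^k$ have $\Cc^2$ norm at most $C^q$. In particular, $\mu_q\leq C^q\omega^k$ on $\B$ for $q\geq1$, after increasing $C$.

\begin{lemma}\label{cln}
If $u$ is $M\omega$-p.s.h.\ on $\B$ and $|u|\leq M$, then $|\int\tau u\,d(\mu_q-\mu)|\lesssim Md^{-q}$.
\end{lemma}

\begin{proof}
By decreasing approximation near the support of $\tau$, we can assume that $u$ is smooth. We can also assume $M=1$. The measure $\mu_q-\mu$ is a sum of $k$ terms $\ddc w\wedge R$, where $w=G_q^\pm-G^\pm$ and $R$ is a product of $k-1$ currents among $\ddc G_q^\pm$ and $\ddc G^\pm$. We have
$$\int\tau u\,\ddc w\wedge R=\int w\,\ddc(\tau u)\wedge R.$$
By \eqref{basic} and the Chern-Levine-Nirenberg inequality \cite[Chapter III]{demailly}, the measures $\omega\wedge R$, $\ddc u\wedge R$ and $i\partial u\wedge\dbar u\wedge R$ have bounded mass on the support of $\tau$. By the Cauchy-Schwarz inequality, so does $\ddc(\tau u)\wedge R$. We conclude since $|w|\lesssim d^{-q}$.
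\end{proof}

\begin{lemma}\label{smooth}
There is $\beta>0$ with the following property. For every $\varphi\in\Q$ and every large $M$, there is a smooth function $\widetilde\varphi$ on $\P^k$ such that
$$|\widetilde\varphi|\leq M,\qquad\ddc\widetilde\varphi\geq-2\omega,\qquad\|\widetilde\varphi\|_{\Cc^2}\leq C^M,\qquad\|\widetilde\varphi-\varphi\|_{L^{\kappa+1}(\mu)}\lesssim e^{-\beta M}.$$
\end{lemma}

\begin{proof}
Put $\varphi':=\max\{\varphi,-M\}$. By \eqref{mod}, the norm $\|\varphi'-\varphi\|_{L^{\kappa+1}(\mu)}$ is exponentially small in $M$. Define $\widetilde\varphi:=\int\varphi'\circ g\,d\lambda(g)$, where $\lambda$ is taken with $N=M$. We have $g^*\omega\leq2\omega$ on the support of $\lambda$, and the density of $\lambda$ has $\Cc^2$ norm $e^{O(M)}$. This gives the first three properties.

The gradients of $\omega$-p.s.h.\ functions are uniformly bounded in $L^1(\omega^k)$, so $\|\widetilde\varphi-\varphi'\|_{L^1(\omega^k)}\lesssim e^{-M}$. Lemma \ref{cln} applies to each term of
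$$|\widetilde\varphi-\varphi'|=2\max\{\widetilde\varphi,\varphi'\}-\widetilde\varphi-\varphi'.$$
It yields $\|\widetilde\varphi-\varphi'\|_{L^1(\mu)}\lesssim Md^{-q}+C^qe^{-M}$ for all $q\geq1$. Taking for $q$ the integer part of a small multiple of $M$, we see that this norm is exponentially small. Since $|\widetilde\varphi-\varphi'|\leq M$, so is the norm in $L^{\kappa+1}(\mu)$.
\end{proof}

\begin{lemma}\label{noise}
Let $N$ be large and let $|t_i|\leq T\leq q$. For at most $\kappa+1$ functions $u_i$ on $\P^k$ with $\|u_i\|_{\Cc^2}\leq1$, we have
$$\Big|\Big\lp\prod_iu_i(x_{t_i})\Big\rp-\int\prod_iu_i\circ f^{t_i}\,d\mu\Big|\lesssim C^Td^{-q}+C^qe^{-N}.$$
\end{lemma}

\begin{proof}
Put $F:=\prod u_i(x_{t_i})$ and parametrize $\M$ by $x_0$ and $g=(g_j)$. Suppose that $x_0\in\B$ and $\|\zeta(g_j)\|\leq e^{-N}$ for all $j$. As $N$ is large, the points $x_j$ stay in $V_+$ for $j\geq0$ and in $V_-$ for $j\leq0$. So they are holomorphic functions of $(x_0,g)$, whose derivatives of order at most $2$ are bounded by $C^q$.

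Since $\bigwedge\lambda_j$ has top degree in $g$, the bracket $\lp\tau(x_0)F\rp$ is the average over $g$ of
$$\delta_s^{-2q}\int_{x_0\in\B}\tau F\;x_{-q}^*\omega^{k-s}\wedge x_q^*\omega^s.$$
After increasing $C$, this integral differs by $O(C^qe^{-N})$ from its value when every $g_j$ is the identity, which is $\int\tau\prod u_i\circ f^{t_i}\,d\mu_q$. The function $\prod u_i\circ f^{t_i}$ has $\Cc^2$ norm $O(C^T)$ on $\B$. So by Lemma \ref{cln} we can replace $\mu_q$ by $\mu$, with an error $O(C^Td^{-q})$.

This proves the estimate with $\lp\tau(x_0)F\rp$ in place of $\lp F\rp$. The case $F=1$ shows that $\lp1-\tau(x_0)\rp\lesssim d^{-q}+C^qe^{-N}$. Since $|F|\leq1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allorders}]
By multilinearity we can assume that $\varphi_i\in\Q$. By \eqref{mod}, these functions are uniformly bounded in $L^{\kappa+1}(\mu)$. Let $\ell=n_r-n_{r-1}$ be the \textit{largest} gap. Translating the times, we assume that $n_{r-1}=0$ and $n_r=\ell$, so that $|n_i|\leq T:=\kappa\ell$. Put
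$$P_-:=\prod_{i<r}\varphi_i\circ f^{n_i}\quad\text{and}\quad P_+:=\prod_{i\geq r}\varphi_i\circ f^{n_i}.$$
We claim that
\begin{equation}\label{block}
\Big|\int P_-P_+\,d\mu-\int P_-\,d\mu\int P_+\,d\mu\Big|\lesssim(\ell+1)^{a+\kappa-1}d^{-\ell}.
\end{equation}
The right hand side is $\lesssim(n+1)^{a+\kappa-1}d^{-n}$ since $\ell\geq n$. All gaps inside $P_-$ and $P_+$ are at least $n$. So the theorem follows from \eqref{block} by induction on $\kappa$.

For bounded $\ell$, the claim follows from H\"older's inequality. Let $\ell$ be large. Choose successively $M$, $q\geq T$ and $N\geq M$, each a large fixed multiple of $\ell$, so that
$$e^{-\beta M}\leq d^{-\ell}\quad\text{and}\quad C^{(\kappa+1)M}\big(C^Td^{-q}+C^qe^{-N}\big)\leq d^{-\ell}.$$
With $\widetilde\varphi_i$ given by Lemma \ref{smooth}, define
$$\Psi:=\prod_{i<r}\widetilde\varphi_i(x_{n_i})\quad\text{and}\quad\Phi:=\prod_{i\geq r}\widetilde\varphi_i(x_{n_i}).$$
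By Lemmas \ref{smooth} and \ref{noise} and H\"older's inequality, the three integrals in \eqref{block} differ from $\lp\Psi\Phi\rp$, $\lp\Psi\rp$ and $\lp\Phi\rp$ by $O(d^{-\ell})$.

We will apply Proposition \ref{key} with $\ell$ in place of $n$. Each $\frac12\widetilde\varphi_i(x_{n_i})$ is admissible. If $u$ and $u'$ are admissible functions of the same group of variables, then
$$\ddc(uu')\geq-N(\ddc u+2\chi_u)-N(\ddc u'+2\chi_{u'})-\tfrac i\pi\partial u\wedge\dbar u-\tfrac i\pi\partial u'\wedge\dbar u'.$$
By \eqref{basic}, the right hand side is at least the opposite of a positive closed form cohomologous to $4N(\chi_u+\chi_{u'})$. Hence $uu'/(8N)$ is admissible. It follows that $\Psi$ and $\Phi$ are admissible functions multiplied by constants $O(N^{r-1})$ and $O(N^{\kappa-r})$. Proposition \ref{key} now gives
$$|\lp\Psi\Phi\rp-\lp\Psi\rp\lp\Phi\rp|\lesssim N^{\kappa+1}\ell^{a-2}d^{-\ell}.$$
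Since $N\lesssim\ell$, this proves \eqref{block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $t>0$ such that the compact set $\{G\leq t\}$ lies in $D$. For a p.s.h.\ function $\varphi:D\to[-1,1]$, put
$$\widehat\varphi:=\max\{\varphi,3G/t-1\}\ \text{ on }\{G<t\},\qquad\widehat\varphi:=3G/t-1\ \text{ elsewhere}.$$
The two expressions agree near $\{G=t\}$, so $\widehat\varphi$ is p.s.h.\ on $\C^k$. It equals $\varphi$ on $K$ and satisfies $|\widehat\varphi|\leq1+3G/t$. Therefore $\widehat\varphi-\frac3{2t}\log(1+\|z\|^2)$ extends to a $\frac3t\omega$-p.s.h.\ function on $\P^k$, and $\|\widehat\varphi\|_\dsh$ is bounded by a constant depending only on $f$ and $D$. It remains to apply Theorem \ref{allorders} with $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(1) Take $z_0$ in the support of $\mu$ and put $h:=\log(1+\|z-z_0\|^2)$. As $\mu$ is not a Dirac mass, $C_0(h,h)>0$. The functions $d_\pm^{-n}h\circ f^{\pm n}$ are p.s.h.\ and uniformly bounded on $D$. By invariance of $\mu$,
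$$C_n(h,d_+^{-n}h\circ f^n)=d_+^{-n}C_0(h,h)\quad\text{and}\quad C_n(d_-^{-n}h\circ f^{-n},h)=d_-^{-n}C_0(h,h).$$
This gives the lower bound, and the limit follows from Theorem \ref{main}.

\medskip
(2) We first find a pair of unbounded p.s.h.\ functions with large correlations, and then make them bounded.

\smallskip\noindent\textit{Coding.} Write $f^j(z,w)=(z_j,z_{j-1})$, so that $z_{j+1}+z_{j-1}=100(z_j^2-1)$. A bounded orbit satisfies $\sup|z_j|<2$. It is therefore a solution of
\begin{equation}\label{code}
z_j=\epsilon_j\sqrt{1+(z_{j-1}+z_{j+1})/100},\qquad\epsilon_j=\pm1,
\end{equation}
with the principal square root. On sequences bounded by $3$, the right hand side is a $\frac1{16}$-contraction for the sup norm. So each sequence of signs determines one orbit in $K$, and $|z_j-\epsilon_j|\leq0.1$. Moreover, changing only signs $\epsilon_i$ with $|i-j|\geq r$ changes $z_j$ by $O(16^{-r})$. Thus $f$ is conjugate on $K$ to the full shift on two symbols. Since $\mu$ has entropy $\log2$ by \cite{bs}, the signs $\epsilon_j$ are independent and uniformly distributed under $\mu$. The involution $\sigma(z,w):=(w,z)$ satisfies $f\circ\sigma=\sigma\circ f^{-1}$.

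\smallskip\noindent\textit{The unbounded pair.} For $|w|<3$, solve \eqref{code} for $j\geq0$, with $z_{-1}=w$ and all $\epsilon_j=1$, and put $\gamma(w):=z_0$. The function $\gamma$ is holomorphic and satisfies
$$|\gamma-1|\leq0.1,\qquad100(\gamma(w)^2-1)-w=\gamma(\gamma(w)).$$
By Cauchy's estimate, $|\gamma'|\leq0.1$ on $\{|w|<2\}$. Put $h:=z-\gamma(w)$. On $\{|z|,|w|<2\}$ we have $h\circ f=hH$, where
$$H:=100(z+\gamma(w))-\frac{\gamma(z)-\gamma(\gamma(w))}{z-\gamma(w)}$$
is holomorphic. Define the p.s.h.\ functions $\psi:=\log|h|-2$ and $\varphi:=\psi\circ\sigma$ on $D$.

On $K$, let $u:=\log|H|$ where $\epsilon_0=1$ and $u:=-\psi$ where $\epsilon_0=-1$. This function is Lipschitz and $u\geq1$. Where $\epsilon_0=1$ we have $-\psi=u-\psi\circ f$. Iterating this relation gives, $\mu$-almost everywhere,
$$-\psi=\sum_{i\geq0}X_i,\qquad X_i:=\mathbf 1_{A_i}\,u\circ f^i,\qquad A_i:=\{\epsilon_0=\dots=\epsilon_{i-1}=1\},$$
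$$-\varphi\circ f^n=\sum_{j\geq0}Y_j,\qquad Y_j:=\mathbf 1_{B_j}\,u\circ\sigma\circ f^{n-j},\qquad B_j:=\{\epsilon_{n-j}=\dots=\epsilon_{n-1}=1\}.$$
Both series converge in $L^2(\mu)$, so $C_n(\varphi,\psi)=\sum_{i,j}C_0(X_i,Y_j)$.

Suppose that $r:=n-i-j\geq0$ and put $t:=i+\lfloor r/2\rfloor$. Up to errors $O(4^{-r})$, the function $u\circ f^i$ depends only on $(\epsilon_l)_{l<t}$, and $u\circ\sigma\circ f^{n-j}$ depends only on $(\epsilon_l)_{l\geq t}$. By independence,
$$|C_0(X_i,Y_j)|\lesssim2^{-i-j}4^{-r}=2^{-n}2^{-r}.$$
These pairs contribute $O(n2^{-n})$ in total.

If $i+j>n$, then $u\geq1$ gives $C_0(X_i,Y_j)\geq\mu(A_i\cap B_j)-O(2^{-i-j})$. The errors again add up to $O(n2^{-n})$. For the $n(n+1)/2$ pairs with $i,j\leq n<i+j$, we have $\mu(A_i\cap B_j)=2^{-n}$. Therefore
\begin{equation}\label{lower}
C_n(\varphi,\psi)\geq\big(n^2/2-O(n)\big)2^{-n}.
\end{equation}

\smallskip\noindent\textit{The bounded pair.} Put $\psi_M:=\max\{\psi,-M\}$ and $\varphi_M:=\psi_M\circ\sigma$. The above series show that $\varphi$ and $\psi$ have exponential tails. So if $M$ is a large fixed multiple of $n$, then
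\begin{equation}\label{trunc}
|C_l(\varphi_M,\psi_M)-C_l(\varphi,\psi)|\lesssim2^{-n}\quad\text{for all }l\geq0.
\end{equation}
The open set $\Sigma:=\{|w|<\max(3,|z|)\}$ contains $D$ and satisfies $f(\Sigma)\subset\Sigma$. Let $L:=10\log(|z|/2)-3$ and define on $\Sigma$
$$\widehat\psi:=\begin{cases}\psi_M&\text{if }|z|\leq2,\\ \max\{\psi,L\}&\text{if }2<|z|<3,\\ L&\text{if }|z|\geq3.\end{cases}$$
We have $\psi>\max\{L,-M\}$ near $|z|=2$ and $\psi<L$ near $|z|=3$. Hence $\widehat\psi$ is p.s.h. It equals $\psi_M$ on $K$, and $|\widehat\psi|\lesssim M+\log^+|z|$.

Let $i:=\lceil\log_2M\rceil=O(\log n)$. The functions $\psi':=2^{-i}\widehat\psi\circ f^i$ and $\varphi':=\psi'\circ\sigma$ are p.s.h.\ on $D$ and bounded there independently of $n$. On $K$ we have $\varphi'=2^{-i}\varphi_M\circ f^{-i}$. By \eqref{lower} and \eqref{trunc},
$$C_n(\varphi',\psi')=4^{-i}C_{n-2i}(\varphi_M,\psi_M)\geq\big((n-2i)^2/2-O(n)\big)2^{-n}.$$
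For large $n$ this is at least $n^22^{-n}/4$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bs} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\C^2$. III. Ergodicity, exponents and entropy of the equilibrium measure, \textit{Math. Ann.} 294 (1992).

\bibitem{bd} F. Bianchi and T.-C. Dinh, Every complex H\'enon map is exponentially mixing of all orders and satisfies the CLT, \textit{Forum Math. Sigma} 12 (2024), e4.

\bibitem{bkl} O. Butterley, N. Kiamari and C. Liverani, Locating Ruelle-Pollicott resonances, arXiv:2012.13145.

\bibitem{demailly} J.-P. Demailly, \textit{Complex analytic and differential geometry}, online book.

\bibitem{dtv} H. De Th\'elin and G. Vigny, Exponential mixing of all orders and CLT for generic birational maps of $\P^k$, arXiv:2402.01178.

\bibitem{dinh} T.-C. Dinh, Decay of correlations for H\'enon maps, \textit{Acta Math.} 195 (2005), 253--264.

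\bibitem{dinh-laminar} T.-C. Dinh, Suites d'applications m\'eromorphes multivalu\'ees et courants laminaires, \textit{J. Geom. Anal.} 15 (2005).

\bibitem{dns} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, Exponential estimates for plurisubharmonic functions and stochastic dynamics, \textit{J. Differential Geom.} 84 (2010).

\bibitem{superpot} T.-C. Dinh and N. Sibony, Super-potentials of positive closed currents, intersection theory and dynamics, \textit{Acta Math.} 203 (2009).

\bibitem{rigidity} T.-C. Dinh and N. Sibony, Rigidity of Julia sets for H\'enon type maps, \textit{J. Mod. Dyn.} 8 (2014).

\bibitem{galli} D. Galli, A cohomological approach to Ruelle-Pollicott resonances and speed of mixing of Anosov diffeomorphisms, arXiv:2405.17045.

\bibitem{sibony} N. Sibony, Dynamique des applications rationnelles de $\P^k$, \textit{Panoramas et Synth\`eses} 8 (1999), 97--185.

\bibitem{vergamini} M. Vergamini, log-H\"older regularity of currents and equidistribution towards Green currents, arXiv:2510.00789.

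\bibitem{vw} M. Vergamini and H. Wu, Mixing and CLT for H\'enon-Sibony maps: plurisubharmonic observables, arXiv:2407.15418.

\bibitem{vigny} G. Vigny, Exponential decay of correlations for generic birational maps of $\P^k$, \textit{Math. Ann.} 362 (2015), 1033--1054.

\bibitem{wu} H. Wu, Exponential mixing property for H\'enon-Sibony maps of $\C^k$, \textit{Ergodic Theory Dynam. Systems} 42 (2022); arXiv:1910.02437.

\end{thebibliography}

\end{document}
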